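\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}\newcommand{\cU}{\mathcal{U}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title[The smooth closing lemma without orientation]{The smooth closing lemma for area preserving diffeomorphisms of non orientable surfaces}
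\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed surface, orientable or not, with a smooth area measure, and let $1\le r\le\infty$. We prove that a $C^r$-generic area preserving diffeomorphism of $S$ has a dense set of periodic points. For $r\geq 2$ this was known, through Floer homology, for orientation preserving maps of orientable surfaces. We settle the two remaining cases: non orientable surfaces and orientation reversing maps. The proof studies homoclinic classes in a finite cover, following Le Calvez and Sambarino, and uses no Floer theory. As an application, the generic centralizer is trivial when $2\le r<\infty$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main theorem}

Throughout, $S$ is a smooth closed connected surface, not necessarily orientable, and $\mu$ is a measure on $S$ with a smooth positive density. For $1\le r\le\infty$, let $\Diff^r_\mu(S)$ be the group of all $C^r$-diffeomorphisms preserving $\mu$. With the $C^r$-topology it is a Baire space. We call $f\in\Diff^r_\mu(S)$ {\it symplectic} if $S$ is orientable and $f$ preserves the orientation.

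The closing problem, the tenth in Smale's list \cite{Sm}, asks whether a non wandering point can be made periodic by a $C^r$-small perturbation. For $f\in\Diff^r_\mu(S)$ every point is non wandering, and the problem amounts to a conjecture that goes back to Poincar\'e: periodic points are generically dense (see \cite[Conjecture 1]{X1}). We prove it on every closed surface and in every isotopy class.

\begin{theorem}\label{t.main}
For $1\le r\le\infty$ there is a residual set $\cR\subset\Diff^r_\mu(S)$ such that the hyperbolic periodic points of every $f\in\cR$ are dense in $S$, and each of them has a transverse homoclinic point.
\end{theorem}

Conjugating an element of $\cR$ by a map close to the identity gives the closing lemma.

\begin{corollary}
For every $x\in S$, the maps for which $x$ is periodic are dense in $\Diff^r_\mu(S)$.
\end{corollary}

\begin{remark*}
The $C^1$ closing lemma for conservative maps is due to Pugh and Robinson \cite{PR}. In higher regularity, Asaoka and Irie \cite{AI} proved it for Hamiltonian diffeomorphisms of surfaces. It was extended to symplectic surface maps by Cristofaro-Gardiner, Prasad and Zhang \cite{CPZ}; see also the independent work of Edtmair and Hutchings \cite{EH}, and \cite{PP}, \cite{Zh} for oriented surfaces with boundary or punctures. As far as we know, the non symplectic case was open for every $r\geq2$, even on the projective plane and for orientation reversing maps of the sphere.

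These proofs detect a local perturbation through a Weyl law, whose leading term is the integral of the Hamiltonian. If $S$ is not orientable, the lift of a local perturbation to the orientation cover has a Hamiltonian that is odd under the deck involution, so this integral is zero. If $f$ reverses the orientation, a local perturbation of $f$ enters twice in $f^2$, with opposite signs, and the integral is again zero. Thus the method gives nothing here. The symplectic theorem cannot be quoted either, because the lifts and the squares in question form meager sets of symplectic maps.
\end{remark*}

\subsection{A more precise statement}

If $S$ is not orientable, let $\pi:\hat S\to S$ be the orientation cover, $\tau$ the deck involution, and $\hat f$ the orientation preserving lift of $f\in\Diff^r_\mu(S)$. If $S$ is orientable, put $\hat S=S$, $\pi=\tau=\mathrm{Id}$ and $\hat f=f$. In both cases $\hat S$ is an orientable surface, of some genus $g\geq0$, and $\mu$ lifts to the measure of an area form $\omega$. The map
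$$F=\hat f^{\,2}$$
preserves $\omega$. The group $G$ generated by $\hat f$ and $\tau$ is abelian, and its elements send $\omega$ to $\pm\omega$. Consider the following conditions.

\begin{itemize}
\item[(G1)] Each periodic point of $F$ is hyperbolic, or elliptic with eigenvalues that are not roots of unity.
\item[(G2)] All intersections between stable and unstable manifolds of hyperbolic periodic points of $F$ are transverse.
\item[(G3)] Each elliptic periodic point of $F$ lies in arbitrarily small closed disks whose boundary consists of finitely many arcs of the stable and unstable manifolds of a hyperbolic periodic point.
\item[(G4)] $F$ has more than $\max(0,2g-2)$ hyperbolic periodic points.
\end{itemize}

Let $\cG^r_\mu(S)$ be the set of maps $f$ satisfying (G1)--(G3), and $\cH^r_\mu(S)$ the set of those satisfying all four conditions. The set $\cG^r_\mu(S)$ is residual, by the theorems of Robinson \cite{R} and Zehnder \cite{Z}. Orientation plays no role in their proofs, since the perturbations are supported in small disks, on which $\mu$ is given by an area form. A periodic point whose return map reverses the local orientation has real eigenvalues, and is generically hyperbolic. Zehnder's construction takes place in an arbitrarily small neighborhood of an elliptic orbit, and therefore lifts to $\hat S$. We will check that (G4) is generic as well.

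\begin{proposition}\label{p.residual}
The set $\cH^r_\mu(S)$ is residual in $\Diff^r_\mu(S)$.
\end{proposition}

The perturbations that create periodic points will be of one simple type. Let $A\subset S$ be a smooth closed annulus with coordinates $(u,v)\in\R/\Z\times[0,v_0]$ in which $\mu=|du\,dv|$. Let $b\geq0$ be a smooth function supported in $(0,v_0)$, with integral $1$. The flow
$$\phi_t(u,v)=(u+t\,b(v),v),$$
extended by the identity, is a {\it shear} supported in $A$. Every two-sided smooth simple loop is the core of arbitrarily thin such annuli. We write
$$f_t=\phi_t\circ f.$$
The shear is {\it inert} for $f$ if there is $\varepsilon>0$ such that, for $|t|\le\varepsilon$, the annulus $A$ contains no periodic point of $f_t$, and no homoclinic or heteroclinic point between hyperbolic periodic points of $f_t$. Our key result concerns each single map satisfying (G1)--(G4).

\begin{proposition}\label{p.key}
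Let $f\in\cH^r_\mu(S)$, and let $\Omega$ be the complement of the closure of its periodic points. If $\Omega\neq\emptyset$, then some shear supported in $\Omega$ is not inert for $f$.
\end{proposition}

Let us deduce Theorem \ref{t.main}. Take a countable basis $(U_i)$ of open sets of $S$, and let $\cP_i$ be the open set of maps having a non degenerate periodic point in $U_i$. A map with a periodic point in $U_i$ lies in $\overline{\cP_i}$, by a local perturbation. So does a map with a homoclinic or heteroclinic point in $U_i$. Indeed, a local perturbation makes the intersection transverse. It then persists for nearby elements of $\cH^r_\mu(S)$, and for these it is a limit of hyperbolic periodic points (Corollary \ref{c.vertices} below).

The set $\cR=\cH^r_\mu(S)\setminus\bigcup_i\partial\cP_i$ is residual. Let $f\in\cR$. If $U_i\subset\Omega$, then $f\notin\overline{\cP_i}$. A closed annulus in $\Omega$ is covered by finitely many such $U_i$, so every shear supported in $\Omega$ is inert. Proposition \ref{p.key} gives $\Omega=\emptyset$. By (G3) and Corollary \ref{c.vertices}, elliptic periodic points are limits of hyperbolic ones. The latter have transverse homoclinic points by Theorem \ref{t.classes} below. This proves Theorem \ref{t.main}.

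Here is the idea behind Proposition \ref{p.key}. Under an inert shear, the stable and unstable manifolds move without changing their pattern of intersections. The area of a region that they bound then varies linearly in $t$, with an {\it integer} slope. Areas stay positive, so small regions have slope zero. All the variation is therefore carried by finitely many invariant annular continua. The rotation numbers of these continua are irrational, and this is incompatible with integer slopes. On the other hand, we can exhibit a region with slope $\pm1$. The argument never uses the sign of the perturbation, which is why it survives the loss of orientation.

\subsection{Organization of the article and sources}

Section \ref{s.prelim} gathers what we need on homoclinic classes and invariant continua. Propositions \ref{p.residual} and \ref{p.key} are proved in Section \ref{s.proof}. Section \ref{s.centralizer} contains an application to Smale's question on centralizers.

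Our starting point is the method by which Le Calvez and Sambarino \cite{LS2} find non contractible periodic orbits. A lift to a double cover is never generic, but it inherits explicit conditions such as (G1)--(G4). The theory of homoclinic classes \cite{LS1} thus applies to it, and one can study how the deck transformation acts on the resulting invariant sets. Shearing inside an annulus without periodic points, as in Lemma \ref{l.annulus}, is an idea of Franks and Le Calvez \cite{FL} and Xia \cite{X1}. Shears are used to change the flux in \cite{X2} and \cite{LS1}. The expression of the areas of homoclinic lobes by sums along orbits is classical \cite{MMP}. The new step is the integrality argument of Lemmas \ref{l.integer}--\ref{l.disk}.

\section{Preliminaries}\label{s.prelim}

\subsection{Homoclinic classes in the orientation cover}

A {\it branch} of a hyperbolic periodic point $z$ is a component of $W^s(z)\setminus\{z\}$ or of $W^u(z)\setminus\{z\}$. If $f\in\cG^r_\mu(S)$, then $F$ satisfies the standing assumptions of \cite{LS1}. We use the following results from that paper (see also \cite[Section 2]{LS2}). The first assertion is due to Mather \cite{Ma}, as extended in \cite{KLN}.

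\begin{theorem}\label{t.classes}
Let $f\in\cG^r_\mu(S)$.
\begin{enumerate}
\item The four branches of a hyperbolic periodic point $z$ of $F$ have the same closure $K(z)$. If $z'\in K(z)$ is a hyperbolic periodic point, then $K(z')=K(z)$.
\item If (G4) holds and $K(z)=K(z')$, possibly with $z=z'$, then each stable branch of $z$ meets each unstable branch of $z'$.
\item If (G4) fails, then $g\geq1$ and $F$ has exactly $2g-2$ periodic points. For $g\geq2$, a power of $F$ is isotopic to the identity. For $g=1$, $F$ is isotopic to a power, possibly trivial, of a Dehn twist.
\end{enumerate}
\end{theorem}

A {\it vertex} of $F$ is a point of $W^s(z)\cap W^u(z')$, for some hyperbolic periodic points $z,z'$. Hyperbolic periodic points count as vertices.

\begin{corollary}\label{c.vertices}
If $f\in\cH^r_\mu(S)$, every vertex of $F$ is a limit of hyperbolic periodic points.
\end{corollary}

\begin{proof}
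If $y\in W^s(z)\cap W^u(z')$, then $z\in K(z')$. So $W^u(z)$ meets $W^s(z')$, and $y$ belongs to a transverse cycle. The Birkhoff--Smale theorem applies.
\end{proof}

\subsection{Invariant continua without periodic points}

A continuum $E\subset\hat S$ is {\it annular} if it has a basis of neighborhoods made of nested closed annuli, each essential in the previous one. An {\it angle} near $E$ is a continuous map $\theta$, of degree $\pm1$, from one of these annuli to $\R/\Z$. If a homeomorphism $\Phi$ preserves $E$, a {\it displacement} of $\Phi$ is a continuous real function $d$, defined near $E$, such that $d=\theta\circ\Phi-\theta$ modulo $1$.

We need two theorems. Koropecki \cite{K1} proved that, for a homeomorphism of a closed orientable surface without wandering points, an invariant continuum containing no periodic point is either annular or the whole torus. Franks and Le Calvez \cite[Proposition 5.4]{FL} considered an area preserving homeomorphism of the annulus, isotopic to the identity, and an invariant essential annular continuum. They proved that every rational number in the interval of rotation numbers of the invariant probability measures on the continuum is realized by a periodic point in it (see \cite{K2} for this formulation).

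\begin{proposition}\label{p.annular}
Let $\Phi$ be a diffeomorphism of $\hat S$ preserving $\omega$, and let $E\neq\hat S$ be an invariant continuum without periodic points.
\begin{enumerate}
\item $E$ is annular.
\item If a homeomorphism $h$ commutes with $\Phi$ and preserves $E$, then $\theta\circ h$ is homotopic to $\theta$ near $E$, for every angle $\theta$. In particular $\Phi$ has a displacement and preserves each side of $E$.
\item A displacement $d$ of $\Phi$ has the same integral for all invariant probability measures on $E$, and this integral is irrational. Hence the Birkhoff averages of $d$ converge to it at every point of $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Item (1) is Koropecki's theorem. Suppose first that $\Phi$ preserves each side of $E$. Take smooth closed annular neighborhoods $N,N'$ of $E$ with $N\cup\Phi(N)\subset\inter N'$. On each side of $E$, the sets $N'\setminus N$ and $N'\setminus\Phi(N)$ have equal areas. By the Oxtoby--Ulam theorem, $\Phi|_N$ extends to an area preserving homeomorphism of $N'$ isotopic to the identity. By the theorem of Franks and Le Calvez, the interval formed by the integrals of $d$ contains no rational number. This is (3).

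In general this argument applies to $\Phi^2$. If $h$ reversed the homotopy class of $\theta$, the rotation number of $\Phi^2$ on $E$ would equal its opposite modulo $1$, and would be rational. This proves (2). Taking $h=\Phi$, we see that the first case always occurs.
\end{proof}

We will also use a consequence of Brouwer's translation theorem: an open disk that is periodic under $F$ contains a periodic point.

\subsection{Trellises and threads}\label{ss.threads}

Fix $f\in\cH^r_\mu(S)$. Let $\Pi\subset\hat S$ be the closure of the periodic points of $F$, let $\hat\Omega=\hat S\setminus\Pi=\pi^{-1}(\Omega)$, and let $\cW$ be the union of the stable and unstable manifolds of all hyperbolic periodic points. These sets are $G$-invariant, and $\cW$ has zero area. All vertices lie in $\Pi$.

An {\it edge} is a compact arc of a stable or unstable manifold whose ends are vertices. A {\it trellis} is a finite union of edges. By (G2) it is a finite graph. Its {\it cells} are the components of its complement. There are countably many edges, and they cover $\cW$ by Theorem \ref{t.classes}.

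\begin{lemma}\label{l.small}
\begin{enumerate}
\item Every periodic point of $F$ has arbitrarily small closed disk neighborhoods bounded by a trellis.
\item If $W^s(z)\cup W^u(z)$ meets $\hat\Omega$, then every point of $W^s(z)\cap W^u(z)$ has arbitrarily small closed disk neighborhoods whose boundary lies in $\hat\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
For elliptic points, (1) is (G3). Let $z$ be hyperbolic, and let $F^q$ fix its branches. Choose four $C^1$ arcs, one crossing each branch transversally. By the inclination lemma, the forward images under $F^q$ of the two arcs crossing the stable branches contain arcs that converge in the $C^1$-topology to any given compact arc of $W^u(z)$, one from each side. The backward images of the other two behave in the same way with respect to $W^s(z)$. These images therefore bound arbitrarily small quadrilaterals around any point of $W^s(z)\cap W^u(z)$, including $z$.

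For (1), take the four arcs to be edges, which is possible by Theorem \ref{t.classes}(2). For (2), take them in $\hat\Omega$. This is possible because the four branches have the same closure, so all of them meet $\hat\Omega$.
\end{proof}

Choose an increasing sequence of trellises $\Gamma_m$ such that $F^{\pm1}(\Gamma_m)\subset\Gamma_{m+1}$ and every edge lies in some $\Gamma_m$. A {\it thread} is a decreasing sequence $\xi=(C_m)$, where $C_m$ is a cell of $\Gamma_m$. The set $X$ of threads is compact, as an inverse limit of finite sets. For a cell $C$ of any trellis, let $[C]\subset X$ be the clopen set of threads with $C_m\subset C$ for large $m$.

The map $F$ induces a homeomorphism $T$ of $X$: the $m$-th cell of $T\xi$ is the one containing $F(C_{m+1})$. The natural map $p:\hat S\setminus\cW\to X$ satisfies $p\circ F=T\circ p$. It sends the area to a finite $T$-invariant measure $\mu_0$ on $X$.

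\begin{lemma}\label{l.atom}
If $\mu_0(\{\xi\})>0$, then $E=p^{-1}(\xi)$ equals $\bigcap_m\overline{C_m}$. It is a periodic annular continuum without periodic points, and a connected component of $\hat S\setminus\cW$.
\end{lemma}

\begin{proof}
An atom of $\mu_0$ is periodic under $T$, so the continuum $E'=\bigcap_m\overline{C_m}$ is periodic under $F$. Every periodic point has a disk neighborhood, bounded by a trellis, of area less than $\mu_0(\{\xi\})$. For large $m$, the cell $C_m$ misses the boundary of this disk and is too large to lie inside, so it lies outside. Thus $E'$ contains no periodic point. Being closed and periodic, it cannot meet $\cW$. Hence $E'\subset C_m$ for all $m$, that is, $E'=E$. A connected subset of $\hat S\setminus\cW$ lies in one fiber of $p$, so $E$ is a component of this set. It is annular by Proposition \ref{p.annular}.
\end{proof}

\section{Proof of Propositions \ref{p.residual} and \ref{p.key}}\label{s.proof}

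A shear $\phi_t$ lifts to a flow $\hat\phi_t$ that commutes with $\tau$ and is supported in $\hat A=\pi^{-1}(A)$. We write $\hat f_t=\hat\phi_t\circ\hat f$ and $F_t=\hat f_t^{\,2}$. For $k\geq1$,
\begin{equation}\label{e.power}
\hat f_t^{\,k}=\hat\phi_t\circ(\hat f\hat\phi_t\hat f^{-1})\circ\dots\circ(\hat f^{\,k-1}\hat\phi_t\hat f^{\,1-k})\circ\hat f^{\,k}.
\end{equation}

\medskip
\noindent\textbf{Proof of Proposition \ref{p.residual}.}
Condition (G4) is open. It is enough to approximate any $f\in\cG^r_\mu(S)$ that violates it by maps that satisfy it. If $f$ is symplectic, this follows from the main theorem of \cite{LS1}, by which a generic symplectic map has a transverse homoclinic point.

Otherwise $G$ contains an orientation reversing element. A non trivial unipotent $2\times2$ matrix commutes with no matrix of negative determinant. So Theorem \ref{t.classes}(3) gives $k\geq1$ such that $\hat f^{\,k}$ is isotopic to the identity.

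For a map $\Phi$ preserving $\omega$ and isotopic to the identity, let $\rot(\Phi)\in H_1(\hat S,\R)$ be the rotation vector of the normalized area. Modulo $H_1(\hat S,\Z)$, it is additive under composition and satisfies $\rot(h\Phi h^{-1})=h_*\rot(\Phi)$ for $h\in G$. The group $G$ acts on homology through a finite group. Let $M$ be the averaging projector of this action, and let $v=\rot(\hat f^{\,k})$. Since $G$ is abelian, $v-Mv$ is rational.

Let $\phi$ be a composition of time maps of shears, and $\hat\phi$ the composition of their lifts. The vector $\rot(\hat\phi)$ is $\tau$-invariant. Formula \eqref{e.power}, which holds equally for $\hat\phi$, gives
$$\rot\big((\hat\phi\circ\hat f)^k\big)=v+k\,M\rot(\hat\phi).$$
For a shear with core $\gamma$, we have $\rot(\hat\phi_t)=t\,[\pi^{-1}(\gamma)]/\area(\hat S)$. Two-sided simple loops span $H_1(S,\R)$, because the boundary of a tubular neighborhood of a one-sided loop represents twice its class. So the classes $[\pi^{-1}(\gamma)]$ span the $\tau$-invariant part of $H_1(\hat S,\R)$. The image of $M$ is a rational subspace. We can therefore choose $\phi$ arbitrarily close to the identity so that $(\hat\phi\circ\hat f)^k$ has a rational rotation vector.

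An area preserving diffeomorphism, isotopic to the identity and with rational rotation vector, has a periodic point if $g=1$ \cite{CZ}, and infinitely many if $g\geq2$ \cite{GLP}. In both cases $\hat\phi\circ\hat f$ has more than $2g-2$ periodic points. After making finitely many periodic orbits of $\phi\circ f$ non degenerate, this property is open. By Theorem \ref{t.classes}(3), nearby elements of $\cG^r_\mu(S)$ satisfy (G4). \qed

\medskip
For the rest of the section we fix $f\in\cH^r_\mu(S)$ with $\Omega\neq\emptyset$, and we use the notation of Section \ref{ss.threads}. If a shear supported in $\Omega$ is inert, then $f_t$ and $f$ have the same periodic points for $|t|\le\varepsilon$.

\begin{lemma}\label{l.annulus}
If $\hat\Omega\cap\cW=\emptyset$, then some shear supported in $\Omega$ is not inert.
\end{lemma}

\begin{proof}
A component $V$ of $\hat\Omega$ lies in a fiber $E$ of $p$, to which Lemma \ref{l.atom} applies. Since $\inter E\subset\hat\Omega$, the set $V$ is a component of $\inter E$. It is therefore an open disk, or an open annulus essential in the annular neighborhoods of $E$. It is periodic and contains no periodic point, so it is an annulus.

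The surface $\pi(V)$ is an annulus or a M\"obius band. Choose a shear in it whose core is an essential two-sided loop. Let $A_0\subset V$ be a lift of $A$, and choose an angle $\theta$ near $E$ that has degree $1$ on the core of $A_0$, oriented by the flow. Let $k>0$ be even, with $\hat f^{\,k}(E)=E$.

Each conjugate of $\hat\phi_t$ in \eqref{e.power} is made of one or two conjugates of $\hat\phi_t|_{A_0}$ by elements $h\in G$. As $E$ is a component of $\hat S\setminus\cW$, either $h(E)\cap E=\emptyset$ or $h(E)=E$. In the first case the conjugate is the identity on $E$. In the second it is supported in $\inter E$, and $\theta\circ h$ has degree $1$ on the core of $A_0$, by Proposition \ref{p.annular}(2). Its displacement, normalized to vanish on $\partial E$, then has integral $t$ over $E$.

It follows that $\hat f_t^{\,k}$ preserves $E$. On $\partial E$, this map and its displacement do not depend on $t$. The integral of the displacement over $E$, with respect to area, changes by a non zero multiple of $t$. By Proposition \ref{p.annular}(3), $\hat f_t^{\,k}$ has a periodic point in $E$ for every $t\neq0$. So the shear is not inert.
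\end{proof}

In the next three lemmas we fix an inert shear supported in $\Omega$, and $t$ ranges over $[-\varepsilon,\varepsilon]$. Note that $\hat f_t=\hat f$ near $\Pi$. Define a map $j_t$ on $\cW$ by
\begin{equation}\label{e.j}
j_t=\begin{cases}\hat f_t^{\,k}\circ\hat f^{-k}&\text{on an unstable edge,}\\ \hat f_t^{-k}\circ\hat f^{\,k}&\text{on a stable edge,}\end{cases}
\end{equation}
where $k$ is large, depending on the edge. The result is independent of $k$. Both formulas fix every point of $\Pi$, so they agree at vertices. The map $j_t$ conjugates $F$ to $F_t$, and sends the stable and unstable manifolds of $F$ bijectively onto those of $F_t$.

Moreover $j_t$ is injective. Suppose that $j_t(y)=j_t(y')=w$, with $y$ on a stable and $y'$ on an unstable manifold. Then $w$ is a vertex of $F_t$. Since the shear is inert, the $\hat f_t$-orbit of $w$ avoids $\hat A$. It is thus an $\hat f$-orbit, and $y=w=y'$.

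Consequently, for every trellis $\Gamma$, the maps $j_t|_\Gamma$ form an isotopy of embedded graphs, which is $C^1$ on the edges and stationary near the vertices. Extend it to an isotopy $(h_t)$ of $C^1$-diffeomorphisms of $\hat S$, with $h_0=\mathrm{Id}$. If $C$ is a cell of $\Gamma$, or a disk bounded by $\Gamma$, put $C_t=h_t(C)$. This set does not depend on the extension. The correspondence respects inclusions between cells of different trellises, and $(F(C))_t=F_t(C_t)$. A point of $\Pi\setminus\Gamma$ never lies on $j_t(\Gamma)$, so it stays in its cell.

\begin{lemma}\label{l.integer}
For every cell $C$ there is $n(C)\in\Z$ such that
$$\area(C_t)=\area(C)+n(C)\,t.$$
\end{lemma}

\begin{proof}
Let $Y$ be the vector field generating $\hat\phi_t$. The form $\iota_Y\omega$ equals $\pm b(v)\,dv$ on each component of $\hat A$, and vanishes elsewhere. Its integral along a path with ends outside $\hat A$ is therefore an integer.

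Let $\gamma$ be a piecewise $C^1$ path with ends in $\Pi$, and let $\gamma_t=\hat f_t^{\,k}(\gamma)$, with $k\in\Z\setminus\{0\}$. By the chain rule, $\gamma_t$ sweeps out signed area at the rate
\begin{equation}\label{e.rate}
\sum_{i\in I}\pm\int_{\hat f_t^{\,i}(\gamma_t)}\iota_Y\omega,\qquad
I=\begin{cases}\{1-k,\dots,0\}&\text{if }k>0,\\ \{1,\dots,|k|\}&\text{if }k<0.\end{cases}
\end{equation}
All the paths in this sum have their ends in $\Pi$. The rate is thus an integer, and it is independent of $t$ by continuity. By \eqref{e.j} this applies to $j_t(e)$, for every edge $e$. It remains to sum over the oriented boundary of $C$.
\end{proof}

Define $p_t:\hat S\setminus j_t(\cW)\to X$ by sending $y$ to the thread $(C_m)$ such that $y\in(C_m)_t$ for all $m$. Then $p_t\circ F_t=T\circ p_t$. Let $\mu_t$ be the image of the area under $p_t$.

\begin{lemma}\label{l.dirac}
There are finitely many distinct atoms $\xi_i$ of $\mu_0$, and non zero integers $n_i$, such that
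$$\mu_t=\mu_0+t\sum_in_i\,\delta_{\xi_i}.$$
\end{lemma}

\begin{proof}
Put $\nu=(\mu_\varepsilon-\mu_0)/\varepsilon$. This is a finite signed measure. By Lemma \ref{l.integer}, $\nu([C])=n(C)$ and $\mu_t=\mu_0+t\nu$. So $\nu$ takes integer values on clopen sets. The total variation $|\nu|$ can be computed with finite clopen partitions, so it has the same property. Each point of the support of $|\nu|$ therefore has mass at least $1$. Hence this support is finite and $\nu=\sum_in_i\delta_{\xi_i}$, with $n_i\in\Z\setminus\{0\}$. Finally, $\mu_\varepsilon$ and $\mu_{-\varepsilon}$ are positive measures, so $\mu_0(\{\xi_i\})\geq\varepsilon$.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{l.disk}
If $P$ is a closed disk bounded by a trellis, then $n(\inter P)=0$.
\end{lemma}

\begin{proof}
Suppose not. Then $\inter P$ contains at least one of the annular continua $E_i=p^{-1}(\xi_i)$. Each $E_i$ contained in $\inter P$ encloses an open disk in $P$. Choose an innermost one, say $E_1$, so that the disk $V$ that it encloses meets no $E_i$.

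The disk $V$ is periodic, so it contains a periodic point. By Lemma \ref{l.small}(1) it meets $\cW$. Stable and unstable manifolds are connected and avoid $E_1$, so $V$ contains a hyperbolic periodic point $c$. Choose $q\geq1$ such that $\Phi=F^q$ fixes $c$, $V$ and every $E_i$, and put $\Phi_t=F_t^q$. We will compute in two ways the mean rotation of $\Phi_t$ around $c$.

\smallskip
\noindent{\it Step 1: a function whose integral has integer slope.}
The set $E_1\cup V$ has a basis of closed disk neighborhoods. Choose an open disk $N\supset E_1\cup V$ that meets no other $E_i$, and identify it with $\C$ by an orientation preserving diffeomorphism. Choose a closed disk neighborhood $N'$ of $E_1\cup V$ with $N'\cup\Phi(N')\subset N$.

By Lemma \ref{l.atom}, some cell of $\xi_1$ has its closure in $\inter N'$. This cell is a bounded face of the plane graph formed by its boundary, so a cycle of that graph encloses it. We obtain a closed disk $Q\subset\inter N'$, bounded by a trellis, with $E_1\cup V\subset\inter Q$. Dropping the first terms of $(\Gamma_m)$, we may assume that every $\Gamma_m$ contains $\partial Q$ and $c$. Reducing $\varepsilon$, we may assume that $Q_t\subset N'$ and $\Phi_t(N')\subset N$.

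The disks $Q$ and $\Phi(Q)$ contain $c$ and have the same area, so their boundaries meet. Hence there is a vertex $a\in\partial Q$ with $\Phi(a)\in\partial Q$. Let $\alpha$ be an arc of $\partial Q$ from $a$ to $\Phi(a)$, and let $\alpha_t=j_t(\alpha)$. Let $\sigma$ be a smooth simple arc in $Q$ from $c$ to $a$. As $\Phi_t(c)=c$ and $\Phi_t(a)=\Phi(a)$, the chain
$$\ell_t=\sigma+\alpha_t-\Phi_t(\sigma)$$
is a cycle in $N$. Let $\Delta_t(y)$ be its winding number around $y$, extended by zero outside $N$. Winding numbers of a cycle made of finitely many regular $C^1$ arcs are bounded, because a short such arc is a graph and subtends an angle of at most $2\pi$ from any point. By \eqref{e.rate}, applied to $\alpha_t$ and $\Phi_t(\sigma)$, there is $n_0\in\Z$ such that
\begin{equation}\label{e.first}
\int\Delta_t\,\omega=\int\Delta_0\,\omega+n_0\,t.
\end{equation}
The Birkhoff average
$$\Delta_t^*=\lim_{k\to\infty}\frac1k\sum_{i=0}^{k-1}\Delta_t\circ\Phi_t^{-i}$$
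exists almost everywhere and has the same integral as $\Delta_t$. We are going to construct a Borel function $\rho$ on $X$, {\it independent of $t$}, such that for every $t$
\begin{equation}\label{e.factor}
\Delta_t^*=\rho\circ p_t\quad\text{almost everywhere.}
\end{equation}
Call a cell of $\Gamma_m$ {\it surrounding} if it lies in $Q$ and contains a simple loop that separates $c$ from $\partial Q$. Let $X_0\subset X$ be the closed set of threads all of whose cells are surrounding. Note that $\xi_1\in X_0$.

\smallskip
\noindent{\it Step 2: threads outside $X_0$.}
Let $C$ be a cell of some $\Gamma_m$ that is not surrounding. There is a piecewise regular $C^1$ path $\sigma'$ from $c$ to $a$ in $Q\setminus C$. Put $\sigma'_t=h_t(\sigma')$, where $(h_t)$ extends $j_t|_{\Gamma_m}$. This path joins $c$ to $a$ in $Q_t\setminus C_t$. Let $\beta_t$ be the winding number function of $\sigma'_t-\sigma$. The function
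$$w_{k,t}=\sum_{i=0}^{k-1}\Delta_t\circ\Phi_t^{-i}+\beta_t-\beta_t\circ\Phi_t^{-k}$$
agrees almost everywhere with the local degree of a singular $2$-chain in $\hat S$, depending continuously on $t$, whose boundary is
$$\sigma'_t+\sum_{i=0}^{k-1}\Phi_t^i(\alpha_t)-\Phi_t^k(\sigma'_t).$$
Away from this boundary, the local degree at $y$ is a locally constant function of $(t,y)$.

Let $\eta=(C_l)$ be a thread such that both $\eta$ and $T^{-qk}\eta$ belong to $[C]$. For large $l$ and all $t$, the cell $(C_l)_t$ lies in $C_t\cap\Phi_t^k(C_t)$ and avoids the arcs $\Phi_t^i(\alpha_t)$, $0\le i<k$. So it misses the boundary above. The local degree on it is therefore an integer $w_k(\eta)$ independent of $t$.

For $\eta\notin X_0$, apply this to the first cell $C$ of $\eta$ that is not surrounding, one path $\sigma'$ being fixed for each $C$. Define $\rho(\eta)$ as the upper limit of $w_k(\eta)/k$ along the integers $k\geq1$ with $T^{-qk}\eta\in[C]$, and as zero if there are only finitely many of them. By Poincar\'e recurrence there are infinitely many for $\mu_t$-almost every $\eta$. Since $\beta_t$ is bounded, \eqref{e.factor} holds on $p_t^{-1}(X\setminus X_0)$.

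\smallskip
\noindent{\it Step 3: threads in $X_0$.}
Let $\eta=(C_m)\in X_0$. Take a simple loop $\gamma\subset C_{m+q}$ around $c$. The loops $\gamma$ and $\Phi(\gamma)$ bound disks of $N$ that contain $c$ and have equal areas, so they meet. The connected set $\Phi(C_{m+q})$ thus meets $C_m$ and avoids $\Gamma_m$, so it lies in $C_m$. Hence $T^q\eta=\eta$, and the continuum
$$Z_t(\eta)=\bigcap_m\overline{(C_m)_t}$$
is invariant under $\Phi_t$.

This continuum contains no periodic point. Indeed, let $y$ be periodic, and let $B$ be a small disk neighborhood of $y$ bounded by a trellis. If $y\neq c$, then $B$ contains no loop of $Q$ around $c$. If $y=c$, some edge issued from $c$ leaves $B$, and this edge meets every loop of $B$ around $c$. In both cases $C_m\not\subset B$ for large $m$, so $C_m\cap B=\emptyset$. Then $(C_m)_t$ is disjoint from $B_t$, which is a neighborhood of $y$.

It follows that $Z_t(\eta)$ is annular and disjoint from $j_t(\cW)$. So it equals $p_t^{-1}(\eta)$, it separates $c$ from $a$, and it lies in
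$$O_t=\big(\inter Q_t\cap\Phi_t(\inter Q_t)\big)\setminus\{c\}.$$
The map $\theta(y)=\frac1{2\pi}\arg\frac{a-y}{c-y}$ is an angle near $Z_t(\eta)$. For $y\in N\setminus\sigma$, let $2\pi\vartheta(y)$ be the variation of $\arg(w-y)$ as $w$ runs along $\sigma$. Then $\vartheta$ is a bounded real determination of $\theta$. Consider
$$d_t=\Delta_t-\vartheta+\vartheta\circ\Phi_t^{-1}.$$
The jumps of $\Delta_t$ across $\sigma$ and $\Phi_t(\sigma)$ are cancelled by those of the last two terms, and $\alpha_t$ does not meet $O_t$. So $d_t(y)$ extends to a continuous function of $(t,y)$, for $y\in O_t$. It equals $\theta\circ\Phi_t^{-1}-\theta$ modulo $1$, so it is a displacement of $\Phi_t^{-1}$.

By Proposition \ref{p.annular}, $d_t$ has the same irrational integral $\rho_t(\eta)$ for all invariant probability measures on $Z_t(\eta)$. Since $\vartheta$ is bounded, $\Delta_t^*=\rho_t(\eta)$ at every point of $Z_t(\eta)$ whose orbit avoids $\sigma$.

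The set of triples $(t,\eta,y)$ with $\eta\in X_0$ and $y\in Z_t(\eta)$ is compact, and limits of invariant measures are invariant. Therefore $\rho_t(\eta)$ is continuous in $(t,\eta)$. As it is always irrational, it does not depend on $t$. We call it $\rho(\eta)$. This completes the proof of \eqref{e.factor}.

\smallskip
\noindent{\it Step 4: the contradiction.}
For $i\neq1$, the set $E_i$ is $\Phi$-invariant, has positive area and does not meet $N$. So $\rho(\xi_i)=0$, by \eqref{e.factor} with $t=0$. Now \eqref{e.first}, \eqref{e.factor} and Lemma \ref{l.dirac} give
$$n_0\,t=\int_X\rho\,d\mu_t-\int_X\rho\,d\mu_0=t\,n_1\,\rho(\xi_1).$$
This is impossible, because $n_0$ and $n_1\neq0$ are integers and $\rho(\xi_1)$ is irrational.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{p.key}.}
By Lemma \ref{l.annulus}, we may assume that $W^s(z)\cup W^u(z)$ meets $\hat\Omega$, for some hyperbolic periodic point $z$ of $F$. Let $F^q$ fix the branches of $z$. Choose homoclinic points $y_1\in W^u_{\rm loc}(z)$ and $y_2\in W^s_{\rm loc}(z)$. By the inclination lemma, for large $l$ there is a small quadrilateral $P$, bounded by two stable and two unstable edges, with consecutive corners
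$$z,\quad F^{-lq}(y_1),\quad x,\quad F^{lq}(y_2).$$
Here $x$ is a homoclinic point of $z$ that is close to $z$ but lies on neither local invariant manifold.

Each of the $G$-orbits of $z,y_1,y_2$ is a finite union of $F^q$-orbits, all converging to periodic points in both directions. So those of their points that are close enough to $z$ lie on $W^s_{\rm loc}(z)\cup W^u_{\rm loc}(z)$. For large $l$, therefore, $x$ is not in the closure of these orbits. Moreover $\pi(x)$ is not recurrent. Thus $\pi(x)$ has a disk neighborhood $D$ with the following property: if $y$ is a corner of $P$ and $f^i(\pi(y))\in D$, then $y=x$ and $i=0$.

By Lemma \ref{l.small}(2), there is a smooth simple loop in $\Omega\cap\inter D$ that surrounds $\pi(x)$. Take a shear supported in a thin annulus around this loop, and suppose that it is inert. We have $\iota_Y\omega=dH$, where $H$ vanishes outside $\pi^{-1}(D)$ and $H(x)=\pm1$. Compute $n(\inter P)$ from \eqref{e.j} and \eqref{e.rate}. Each integral is the difference of the values of $H\circ\hat f^{\,i}$ at two corners, with $i\le0$ for the unstable sides and $i\geq1$ for the stable sides. Exactly one term is non zero, namely the term $i=0$ of the unstable side ending at $x$. Hence $n(\inter P)=\pm1$, which contradicts Lemma \ref{l.disk}. So this shear is not inert. \qed

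\section{An application to centralizers}\label{s.centralizer}

Smale's twelfth problem \cite{Sm} concerns diffeomorphisms that commute only with their own powers. Bonatti, Crovisier and Wilkinson proved that they are $C^1$-generic, with or without an invariant volume \cite{BCW1}, \cite{BCW2}. Burslem \cite{Bu} obtained partial results for area preserving maps of the sphere in higher regularity. Theorem \ref{t.main} leads to the following statement. We do not settle the case $r=\infty$ of this second problem.

\begin{theorem}\label{t.centralizer}
Let $2\le r<\infty$. For $f$ in a residual subset of $\Diff^r_\mu(S)$, every $C^r$-diffeomorphism commuting with $f$ is a power of $f$.
\end{theorem}

The division of the proof into a local step, a large derivative step and a compactness argument comes from \cite{BCW2}. The local step is close to work of Rocha and Varandas on basic sets \cite{RV}. Shrinking $\cR$, we add the standard generic condition that distinct hyperbolic periodic orbits have distinct Lyapunov exponents.

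\begin{lemma}\label{l.local}
Let $f\in\cR$ commute with a $C^s$-diffeomorphism $h$, where $1\le s\le r$. For every hyperbolic periodic orbit $O$ there is a unique integer $k=k_h(O)$ such that $h$ and $f^k$ have the same $s$-jet at each point of $W^s(O)$. If $k_h$ is bounded, then $h$ is a power of $f$.
\end{lemma}

\begin{proof}
The map $h$ preserves every hyperbolic periodic orbit. Let $x$ be a transverse homoclinic point of some $z\in O$. The closure of its orbit is a Hausdorff limit of hyperbolic periodic orbits, so it is preserved by $h$. Thus $h(x)=f^k(x)$ for a unique $k$, and $f^{-k}h$ fixes $x$ and $z$.

On $W^s(z)$, a power of $f$ is a $C^2$ contraction, hence $C^1$-conjugate to a linear one. A $C^1$ map of $\R$ commuting with a linear contraction is linear. So $f^{-k}h$ is the identity on $W^s(z)$, and then on $W^s(O)$. By the inclination lemma, each point of $W^s(O)$ is accumulated by $W^s(O)$ along a transverse curve. A $C^1$ function vanishing on $W^s(O)$ therefore has zero differential there. Induction gives the equality of jets.

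If $k_h$ is bounded, then by Theorem \ref{t.main} finitely many of the closed sets $\{h=f^k\}$ cover $S$. Their pairwise intersections are finite. The complement of a finite set in $S$ is connected, so one of them is $S$.
\end{proof}

Fix a finite atlas in which $\mu$ is Lebesgue measure, each chart being relatively compact in a larger one. Let $\|h\|_{r,y}$ be the largest norm of the derivatives of orders $1,\dots,r$ of $h$ at $y$, read in these charts, and let $\|h\|_r=\sup_y\|h\|_{r,y}$.

\begin{lemma}\label{l.large}
Let $\cU$ be a neighborhood of $f$ in $\Diff^r_\mu(S)$, and let $L\geq1$. There is $K$ with the following property. Given finitely many hyperbolic periodic orbits $O_i$ and integers $k_i\geq K$, there is $f'\in\cU$, arbitrarily $C^1$-close to $f$ and equal to $f$ near the $O_i$, such that for each $i$ we have $\|f'^{\,k_i}\|_{r,y}>L$ at some point $y$ of the $f'$-stable manifold of $O_i$.
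\end{lemma}

\begin{proof}
Let $\psi_t$ be a compactly supported Hamiltonian flow of the plane, equal to $(w_1,w_2+tw_1^r)$ near $0$ for $|t|\le1$. The map $w\mapsto\lambda\psi_{\delta\lambda^{r-1}}(w/\lambda)$ equals $(w_1,w_2+\delta w_1^r)$ near $0$, and its support has size $O(\lambda)$. Its difference with the identity has $j$-th derivative $O(\delta\lambda^{r-j})$. Fix $\delta>0$ so that precomposing $f$ with any number of such maps, in orthonormal frames of the charts and with small disjoint supports, gives an element of $\cU$. Take $K>2L^{r+3}/\delta$.

Choose non periodic points in the $W^s(O_i)$, on distinct orbits. For small $\lambda$ the perturbations made along these orbits do not interfere, so we treat one orbit $(x_l)_{l\geq0}$ and one integer $k$. If $\|f^k\|_{r,x_l}>L$ for some $l$, there is nothing to do. Otherwise fix a chart at each $x_l$ and a non zero vector at $x_0$. Write its image at $x_l$ as $a_le_l$, with $a_l>0$ and $|e_l|=1$. Determinants are $\pm1$, so $L^{-1}\le a_{l+k}/a_l\le L$. Shift the indices so as to start at a minimum of $a_0,\dots,a_{k-1}$, and normalize. Then $a_0=1$, $a_k\le L$, and $a_l\geq L^{-1}$ for $0\le l<k$.

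Choose unit normals $e_l^\perp$ such that $Df$ respects the sides that they define. For $0\le l<k$, precompose $f$ near $x_l$ with the map above, written in the frame $(e_l,e_l^\perp)$. The orbit is unchanged. The $e_k^\perp$-component of $D^rf^k(x_0)(e_0,\dots,e_0)$ increases by
$$r!\,\delta\sum_{l=0}^{k-1}a_l^{\,r}\,\frac{a_l}{a_k}\geq\delta kL^{-r-2}>2L,$$
so it now exceeds $L$. As $r\geq2$, the perturbation tends to zero in the $C^1$-topology when $\lambda\to0$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t.centralizer}.}
Let $\mathcal D_L$ be the set of $C^r$-diffeomorphisms $h$ with $\|h^{\pm1}\|_r\le L$. Its closure in $\Diff^1(S)$ is compact. Let $\cB_L$ be the set of $f\in\cR$ that commute with some $h\in\mathcal D_L$ lying at $C^0$-distance at least $1/L$ from every power of $f$. Large positive or negative powers of $f\in\cR$ collapse an arc, so a diffeomorphism that is not a power of $f$ is at positive distance from the set of powers. It is therefore enough to show that each $\cB_L$ is nowhere dense.

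Suppose that $\cB_L$ is dense in a non empty open set $\cU$, and take $f\in\cU\cap\cR$. We use the following fact. Let $f_n\in\cR$ commute with $h_n$, and suppose that $f_n\to f$ and $h_n\to h$ in $\Diff^1(S)$. If $O^n$ is the continuation of a hyperbolic periodic orbit $O$ of $f$, then
\begin{equation}\label{e.k}
k_{h_n}(O^n)=k_h(O)\quad\text{for large }n.
\end{equation}
Indeed, these integers are bounded, because $Dh_n^{\pm1}$ is bounded in the stable direction of $O^n$. Any limit value $k$ satisfies $h=f^k$ on the local stable manifold of $O$.

Let $\cZ$ be the compact set of elements of the closure of $\mathcal D_L$ that commute with $f$ and lie at distance at least $1/L$ from its powers. For $h\in\cZ$, the function $k_h$ is unbounded, by Lemma \ref{l.local}. By \eqref{e.k}, $h\mapsto k_h(O)$ is locally constant on $\cZ$. So there are finitely many pairs $(O_i,k_i)$, with $k_i\geq K$, such that each $h\in\cZ$ satisfies $|k_h(O_i)|=k_i$ for some $i$.

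The inequalities of Lemma \ref{l.large} persist under $C^r$-small perturbations. They hold, therefore, for a sequence $f_n\in\cB_L$ converging to $f$ in the $C^1$-topology. Let $h_n\in\mathcal D_L$ be the corresponding commuting maps. A subsequence converges to some $h\in\cZ$. By \eqref{e.k} and Lemma \ref{l.local}, for some $i$ and some large $n$, the map $f_n^{k_i}$ has the $r$-jet of $h_n$ or of $h_n^{-1}$ along $W^s(O_i^n)$. Thus $\|f_n^{k_i}\|_{r,y}\le L$ on this set, a contradiction. \qed

\end{document}
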